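\documentclass[oneside,abstracton]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conc}{Conc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\pyr}{pyr}

\title{The Centro-Affine Hadwiger Theorem\\ and Milnor $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

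\begin{document}
\maketitle

\begin{abstract}
The $\SL(n)$-invariant valuations on polytopes containing the origin in their interiors are classified without any regularity assumption and for values in an arbitrary abelian group. Apart from the Euler characteristic, the volume, and the polar volume, exactly one further invariant occurs. It takes values in the $n$-th Milnor $K$-group of the reals. As a consequence, the centro-affine Hadwiger theorem is extended to valuations on convex bodies which are upper semicontinuous merely along sequences of constant volume and constant polar volume.
\end{abstract}

{\small Mathematics subject classification: 52B45, 52A20, 19D45}

\section{Introduction}

A map $\mu$ from a family $\mathcal S$ of sets to an abelian group is called a valuation if
\[\mu(K)+\mu(L)=\mu(K\cup L)+\mu(K\cap L)\]
holds as soon as all four sets belong to $\mathcal S$. By Hadwiger's theorem \cite{Had}, the intrinsic volumes span the space of continuous, rigid motion invariant, real valued valuations on convex bodies. Knoerr \cite{Kno} recently showed that on polytopes measurability is enough. Some hypothesis of this kind is needed, as Dehn's invariants show.

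Centro-affine geometry deals with the space $\cK_o^n$ of convex bodies in $\R^n$ which have the origin as an interior point, and with the action of $\SL(n)$ on it. Building on work of Ludwig \cite{Lud02} and of Ludwig and Reitzner \cite{LR10}, Haberl and Parapatits \cite{HP14} proved the following counterpart of Hadwiger's theorem.

\begin{theorem}[Haberl and Parapatits]\label{HP}
Let $n\ge2$. The upper semicontinuous and $\SL(n)$-invariant valuations $\mu:\cK_o^n\to\R$ are precisely the maps
\[\mu(K)=c_0+c_1V_n(K)+c_2V_n(K^*)+\Omega_\varphi(K)\]
with $c_0,c_1,c_2\in\R$ and $\varphi\in\Conc(\R_+)$.
\end{theorem}

In this formula $V_n$ is the volume, $K^*$ is the polar body, and $\Omega_\varphi$ is an Orlicz affine surface area (see Section \ref{prelim}).

We weaken the topological hypothesis. Call $\mu:\cK_o^n\to\R$ \emph{upper semicontinuous at fixed volumes} if $\limsup_j\mu(K_j)\le\mu(K)$ holds for those sequences $K_j\to K$ in $\cK_o^n$ which satisfy
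\[V_n(K_j)=V_n(K)\quad\text{and}\quad V_n(K_j^*)=V_n(K^*)\qquad\text{for all }j.\]
This condition never compares bodies of different volume or of different polar volume. It implies neither measurability nor local boundedness.

\begin{theorem}\label{main1}
Let $n\ge2$. A map $\mu:\cK_o^n\to\R$ is an $\SL(n)$-invariant valuation which is upper semicontinuous at fixed volumes if and only if there are $c_0\in\R$, additive functions $\psi_1,\psi_2:\R\to\R$, and $\varphi\in\Conc(\R_+)$ with
\[\mu(K)=c_0+\psi_1(V_n(K))+\psi_2(V_n(K^*))+\Omega_\varphi(K)\]
for every $K\in\cK_o^n$.
\end{theorem}

The core of \cite{HP14} is a classification on the set $\cP_o^n$ of polytopes in $\cK_o^n$. Its strongest version so far is also due to Haberl and Parapatits \cite{HP16}: every Borel measurable $\SL(n)$-invariant valuation $\cP_o^n\to\R$ has the form $c_0+c_1V_n(P)+c_2V_n(P^*)$. Measurability is assumed in their results on tensor valuations \cite{HP17} as well. If the origin is allowed to lie on the boundary, then classifications without regularity are known, see Ludwig and Reitzner \cite{LR17} and, for tensors, Zeng and Cheng \cite{ZC}. The only irregular terms in \cite{LR17} are additive functions of volumes. These results do not apply to $\cP_o^n$, as the polar volume already shows.

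We remove the regularity assumption on $\cP_o^n$ altogether. The answer is not obtained by merely replacing linear functions by additive ones. For $n\ge2$ let $\M_n$ be the abelian group generated by symbols $\{x_1,\ldots,x_n\}$ with positive real entries, subject to the relations
\begin{align*}
\{\ldots,xy,\ldots\}&=\{\ldots,x,\ldots\}+\{\ldots,y,\ldots\},\\
\{x_1,\ldots,x_n\}&=0\qquad\text{if $x_i=x_j$ or $x_i+x_j=1$ for some $i\ne j$.}
\end{align*}
Up to a direct summand of order two, this is the Milnor $K$-group $K_n^M(\R)$ (see \cite[Example 1.6]{Mil}). In \eqref{sigma} below we write down an $\SL(n)$-invariant valuation $\sigma:\cP_o^n\to\M_n$ with
\begin{equation}\label{cross}
\sigma[-a_1e_1,b_1e_1,\ldots,-a_ne_n,b_ne_n]=\Big\{\frac{b_1}{a_1},\ldots,\frac{b_n}{a_n}\Big\}
\end{equation}
for all $a_i,b_i>0$, where square brackets denote convex hulls. We call it the \emph{symbol valuation}.

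\begin{theorem}\label{main2}
Let $n\ge2$ and let $A$ be an abelian group. A map $\mu:\cP_o^n\to A$ is an $\SL(n)$-invariant valuation if and only if there are $c_0\in A$ and group homomorphisms $\psi_1,\psi_2:\R\to A$ and $\theta:\M_n\to A$ with
\[\mu(P)=c_0+\psi_1(V_n(P))+\psi_2(V_n(P^*))+\theta(\sigma(P))\]
for every $P\in\cP_o^n$. The data $c_0,\psi_1,\psi_2,\theta$ are uniquely determined by $\mu$.
\end{theorem}

The last term is present in every dimension, already for $A=\R$. Since $\sigma$ changes its sign under reflections, there are real valued $\SL(n)$-invariant valuations which distinguish a polytope from its mirror image. One may regard $\sigma$ as a centro-affine Dehn invariant. Theorem \ref{main2} is the main ingredient in the proof of Theorem \ref{main1}. It also yields classifications of locally bounded and of monotone valuations, see Section \ref{cor}.

Our proof follows the plan of \cite{Lud02,HP14}: reduce to double pyramids, split off the contribution of shears, evaluate a triangle in different ways, and use induction on the dimension. That the odd part of a planar valuation gives rise to a biadditive function was observed in \cite{HP16}, where measurability is then used to discard this function. Milnor $K$-groups are known to arise from configurations of vectors in the homology of linear groups, see Nesterenko and Suslin \cite{NS} and Hutchinson and Tao \cite{HT}. Their work suggested the form of $\sigma$, but no result from $K$-theory will be used. The principal new steps are the construction of $\sigma$, the solution of the planar functional equations without regularity, a reflection argument which replaces the characterization \cite{LudM} of the moment vector used in \cite{HP14}, and the truncation argument of Section \ref{bodies}.

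\section{Preliminaries}\label{prelim}

We refer to Schneider \cite{Sch} for background on convex bodies. Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$. For $0\le k\le n$ we identify $\R^k$ with the span of $e_1,\ldots,e_k$. The multiplicative groups of positive and of nonzero reals are $\R_+$ and $\R^\times$. Put
\[H_\xi=\{x\in\R^n:\s{\xi}{x}\le1\},\qquad \xi\in\R^n,\]
so that $K^*=\bigcap_{\xi\in K}H_\xi$. We write $V_n^*(K)=V_n(K^*)$; this is an $\SL(n)$-invariant valuation on $\cK_o^n$. Convergence refers to the Hausdorff metric. The body $K\cap H_\xi$ depends continuously on $(K,\xi)\in\cK_o^n\times\R^n$.

The cross-polytopes in \eqref{cross} form the set $\cQ^n$. A \emph{straight double pyramid} is a polytope $[P,I]$ with $P\in\cP_o^{n-1}$ and $I=[-ae_n,be_n]$, $a,b>0$. It satisfies
\begin{equation}\label{volumes}
V_n[P,I]=\tfrac1n(a+b)V_{n-1}(P),\qquad V_n^*[P,I]=(a^{-1}+b^{-1})V_{n-1}^*(P).
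\end{equation}
If $P$ and $R$ are polytopes with the origin in their relative interiors which span complementary subspaces, then the gauge function of $[P,R]$ is the sum of those of $P$ and $R$. Hence $\mu[P,R]$ is a valuation in each argument if $\mu$ is a valuation.

Throughout, $A$ is an abelian group. The group $\Hom(\R,A)$ of additive maps is a real vector space under $(t\psi)(x)=\psi(tx)$. An additive map $\R\to\R$ is linear if it is measurable or bounded from one side on an interval (see \cite{Kuc}).

The group $\M_n$ is divisible, and a symbol changes its sign if two entries are exchanged. Moreover,
\begin{equation}\label{steinberg}
\{\ldots,|x|,|y|,\ldots\}=0\qquad\text{for }x,y\in\R^\times\text{ with }x+y=1.
\end{equation}
Indeed, if for example $y<0$, then $1/x+|y|/x=1$ and thus $0=\{\ldots,1/x,|y|/x,\ldots\}=-\{\ldots,x,|y|,\ldots\}$.

If $d_1,\ldots,d_n$ are derivations of the field $\R$, then $\theta\{x_1,\ldots,x_n\}=\det(d_i(x_j)/x_j)$ defines a homomorphism $\M_n\to\R$, because two columns are proportional if $x_j=x_k$ or $x_j+x_k=1$. For algebraically independent $x_1,\ldots,x_n$ there are derivations with $d_i(x_j)=\delta_{ij}x_j$. So nonzero homomorphisms $\M_n\to\R$ exist. They are necessarily irregular.

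\begin{lemma}\label{irregular}
Let $\theta:\M_n\to\R$ be a homomorphism. If $\theta\{x_1,\ldots,x_n\}$ is Borel measurable on $\R_+^n$, or bounded from one side on a nonempty open set, then $\theta=0$.
\end{lemma}
\begin{proof}
For $x_2,\ldots,x_n$ in suitable open intervals not containing $1$, the map $x_1\mapsto\theta\{x_1,\ldots,x_n\}$ is a multiple of $\log x_1$. It vanishes at $x_1=x_2$, and hence identically. It remains to note that each open interval generates the group $\R_+$.
\end{proof}

Let $\Pi^n$ be the additive group generated by the indicator functions $\one_P$, $P\in\cP_o^n$, where functions which agree almost everywhere are identified. Linear maps act by $\phi f=f\circ\phi^{-1}$. We often write $P$ for $\one_P$. We need a version for $\cP_o^n$ of the classical extension theorems of Volland and Groemer (see \cite[Section 6.2]{Sch}).

\begin{lemma}\label{extension}
Every valuation $\mu:\cP_o^n\to A$ extends uniquely to a homomorphism $\mu:\Pi^n\to A$.
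\end{lemma}
\begin{proof}
Define commuting operators on maps $\nu:\cP_o^n\to A$ by $(E_\xi\nu)(P)=\nu(P\cap H_\xi)$ and $D_\xi\nu=\nu-E_\xi\nu$. We claim that
\begin{equation}\label{cover}
(D_{\xi_1}\cdots D_{\xi_k}\mu)(P)=0\qquad\text{if }P\subset H_{\xi_1}\cup\ldots\cup H_{\xi_k}.
\end{equation}
This is trivial for $k=1$, and it is the valuation property for $k=2$. Let $k\ge3$. The image of $P$ under $x\mapsto(\s{\xi_i}{x}-1)_{i}$ misses the open positive orthant of $\R^k$. By separation, there are $\lambda_i\ge0$ with sum one such that $\sum\lambda_i\s{\xi_i}{x}\le1$ on $P$. Choose $\eta\in[\xi_1,\xi_2]$ with $(\lambda_1+\lambda_2)\eta=\lambda_1\xi_1+\lambda_2\xi_2$. Then
\[P\subset H_\eta\cup H_{\xi_3}\cup\ldots\cup H_{\xi_k}\qquad\text{and}\qquad H_\eta\subset H_{\xi_1}\cup H_{\xi_2}.\]
Evaluate the identity
\[D_{\xi_1}\cdots D_{\xi_k}\mu=D_{\xi_1}D_{\xi_2}\big(D_\eta D_{\xi_3}\cdots D_{\xi_k}\mu\big)+E_\eta D_{\xi_3}\cdots D_{\xi_k}\big(D_{\xi_1}D_{\xi_2}\mu\big)\]
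at $P$. The first bracket is then evaluated only at subsets of $P$, and the second only at subsets of $H_\eta$. So \eqref{cover} follows by induction.

Now suppose that $\sum m_i\one_{P_i}=0$ almost everywhere, with $m_i\in\Z$. We must show that $\sum m_i\mu(P_i)=0$. Choose $B\in\cP_o^n$ containing all $P_i$, and write $P_i=\bigcap_{j\in S_i}H_{\xi_j}$ with $S_i\subset\{1,\ldots,N\}$. For $J\subset\{1,\ldots,N\}$ put
\[B_J=B\cap\bigcap_{j\notin J}H_{\xi_j},\qquad Z_J=B_J\setminus\bigcup_{j\in J}H_{\xi_j},\qquad \mu_J=\Big(\prod_{j\in J}D_{\xi_j}\,\mu\Big)(B_J).\]
Expanding the identity operator $\prod_{j\notin S_i}(D_{\xi_j}+E_{\xi_j})$ gives $\mu(P_i)=\sum_{J\cap S_i=\emptyset}\mu_J$. Thus $\sum m_i\mu(P_i)=\sum_Jm(J)\mu_J$, where $m(J)$ is the sum of those $m_i$ with $J\cap S_i=\emptyset$. If $Z_J$ is empty, then $\mu_J=0$ by \eqref{cover}. Otherwise $Z_J$ has positive volume and $\sum m_i\one_{P_i}$ equals $m(J)$ on $Z_J$, so $m(J)=0$.
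\end{proof}

The extension inherits $\SL(n)$-invariance. It allows us to use double pyramids which are not convex. Let $n\ge2$ and let $h(u)$ denote the last coordinate of $u$. For $f\in\Pi^{n-1}$ and $h(u)\ne0$, let $\pyr(f,u)$ have the value $\sgn(h(u))f(z)$ at $(1-t)z+tu$, where $z\in\R^{n-1}$ and $0<t<1$, and the value zero elsewhere. Thus $\pyr(P,u)=\sgn(h(u))\one_{[P,u]}$. Set
\[S(f;u,v)=\pyr(f,u)-\pyr(f,v).\]
This is additive in $f$, and
\begin{equation}\label{chain}
S(f;u,v)+S(f;v,w)=S(f;u,w).
\end{equation}
We have $S(f;u,v)\in\Pi^n$. Indeed, if $P\in\cP_o^{n-1}$ and $w$ is close to the origin with $h(u)h(w)<0$, then $S(P;u,w)=\pm\one_{[P,u,w]}$. By \eqref{chain}, the claim follows first for $h(u)h(v)>0$ and then in general.

Call an $n$-simplex $T=[v_0,\ldots,v_n]\subset\R^n$ \emph{generic} if no nonempty subfamily of the barycentric coordinates $\lambda_0,\ldots,\lambda_n$ of the origin has sum zero. The origin need not belong to $T$. The next lemma takes the place of Ludwig's reduction to double pyramids \cite{Lud02}.

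\begin{lemma}\label{simplices}
The indicator functions of generic simplices belong to $\Pi^n$ and generate it. Let $n\ge2$, let $T$ be generic, and let $j\ne k$. After a map in $\SL(n)$ has been applied, the vertices $v_i$ with $i\ne j,k$ span $\R^{n-1}$ and $\one_T=\pm S(f;v_j,v_k)$ for some $f\in\Pi^{n-1}$.
\end{lemma}
\begin{proof}
Any $n$ vertices of $T$ are linearly independent. So we can arrange that the $v_i$, $i\ne j,k$, span $\R^{n-1}$, and then $v_j,v_k\notin\R^{n-1}$. The line through $v_j$ and $v_k$ meets $\R^{n-1}$ in $w=(\lambda_jv_j+\lambda_kv_k)/(\lambda_j+\lambda_k)$. The simplex $T'\subset\R^{n-1}$ with vertices $w$ and $v_i$, $i\ne j,k$, is generic. Up to null sets, $T$ is the union of $[T',v_j]$ and $[T',v_k]$ if $w$ lies between $v_j$ and $v_k$, and their difference otherwise. Hence $\one_T=\pm S(T';v_j,v_k)$. Since intervals with nonzero endpoints belong to $\Pi^1$, induction gives $\one_{T'}\in\Pi^{n-1}$ and $\one_T\in\Pi^n$.

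Given $P\in\cP_o^n$, triangulate its boundary and form cones with a common apex $v_0\in\inte P$. If $[v_1,\ldots,v_n]$ is a boundary simplex and $v_0=\sum t_iv_i$, then the barycentric coordinates of the origin are proportional to $(-1,t_1,\ldots,t_n)$. So all cones are generic provided that $v_0$ avoids finitely many hyperplanes.
\end{proof}

The \emph{shear term} of an $\SL(n)$-invariant valuation $\mu:\cP_o^n\to A$ is
\[\hat\mu(f,z)=\mu\big(S(f;z+e_n,e_n)\big),\qquad f\in\Pi^{n-1},\ z\in\R^{n-1}.\]

\begin{lemma}\label{shear}
Let $n\ge2$. The shear term is additive in each argument, and
\begin{align}
\mu\big(S(f;u,v)\big)&=\mu\big(S(f;h(u)e_n,h(v)e_n)\big)+\hat\mu\Big(f,\frac u{h(u)}-\frac v{h(v)}\Big),\label{split}\\
\hat\mu(f,z)&=\hat\mu(\phi f,|\det\phi|\,\phi z)\qquad\text{for }\phi\in\GL(n-1).\label{equiv}
\end{align}
If $\mu$ vanishes on straight double pyramids and $\hat\mu=0$, then $\mu=0$.
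\end{lemma}
\begin{proof}
The shears $u\mapsto u+h(u)y$, $y\in\R^{n-1}$, belong to $\SL(n)$. Hence $\mu(S(f;x+e_n,y+e_n))=\hat\mu(f,x-y)$, and additivity in $z$ follows from \eqref{chain}. Write $\bar u=u/h(u)$ and $\bar v=v/h(v)$. In
\[S(f;u,v)=S(f;u,\bar u)+S(f;\bar u,\bar v)+S(f;\bar v,v),\]
the outer terms can be sheared to $S(f;h(u)e_n,e_n)$ and $S(f;e_n,h(v)e_n)$. This proves \eqref{split}. Let $d=\det\phi$ and extend $\phi$ to an element of $\SL(n)$ by $e_n\mapsto e_n/d$. It maps $S(f;z+e_n,e_n)$ to $\sgn(d)S(\phi f;\phi z+e_n/d,e_n/d)$, so \eqref{split} gives \eqref{equiv}.

If $\mu$ vanishes on straight double pyramids, then the first summand in \eqref{split} is always zero by \eqref{chain}. The last assertion now follows from Lemma \ref{simplices}.
\end{proof}

By additivity, $\hat\mu(P,\cdot)$ is determined by its values near the origin. For $P\in\cP_o^{n-1}$ and small $z$, equation \eqref{split} reads
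\begin{equation}\label{small}
\hat\mu(P,z)=\mu[P,z+e_n,-e_n]-\mu[P,e_n,-e_n].
\end{equation}

Finally, let $\Conc(\R_+)$ be the set of concave $\varphi:\R_+\to[0,\infty)$ with $\varphi(t)\to0$ as $t\to0$ and $\varphi(t)/t\to0$ as $t\to\infty$. With $\varphi(0)=0$, put
\[\Omega_\varphi(K)=\int_{\partial K}\varphi\Big(\frac{\kappa(K,x)}{\s{x}{u(K,x)}^{n+1}}\Big)\s{x}{u(K,x)}\,d\mathcal H^{n-1}(x),\]
where $\kappa(K,x)$ is the generalized Gauss curvature and $u(K,x)$ the outer unit normal. The following theorem from \cite{LR10} is the only classification result on which we rely. It is not needed for Theorem \ref{main2}.

\begin{theorem}[Ludwig and Reitzner]\label{LR}
Let $n\ge2$. The upper semicontinuous and $\SL(n)$-invariant valuations $\cK_o^n\to\R$ which vanish on $\cP_o^n$ are precisely the maps $\Omega_\varphi$ with $\varphi\in\Conc(\R_+)$.
\end{theorem}

\section{Proof of the Main Results}

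We begin with the construction of $\sigma$. Theorem \ref{main2} is then proved for $n=2$ and for $n\ge3$, after a lemma on intervals. Theorem \ref{main1} comes last.

\subsection{The Symbol Valuation}

Let $L\subset\R^n$ be a nonempty affine subspace with $0\notin L$. Its \emph{level} is the least $k$ for which $L$ meets $\R^k$. The coordinate $x_k$ has no zero on the affine space $L\cap\R^k$, so it is constant there. Let $\tau(L)>0$ be the absolute value of this constant. If $L'\subset L$, then the level of $L'$ is at least that of $L$, and equality implies $\tau(L')=\tau(L)$. For a proper face $F$ of $P\in\cP_o^n$, the level of $F$ and $\tau(F)$ are those of $\aff F$.

A \emph{flag} $\cF$ of $P$ is a chain $F_1\supset\ldots\supset F_n$ of faces with $\dim F_k=n-k$. Its sign is $\eps(\cF)=\sgn\det(p_1,\ldots,p_n)$, where $p_k$ is any relative interior point of $F_k$. Define
\begin{equation}\label{sigma}
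\sigma(P)=\sum_{\cF}\eps(\cF)\,\{\tau(F_1),\ldots,\tau(F_n)\}\in\M_n.
\end{equation}
A flag can contribute only if $F_k$ has level $k$ for all $k$, since otherwise two entries agree.

Given a flag and an index $i$, exactly one other flag differs from it only in $F_i$. The two flags correspond to adjacent simplices of the barycentric subdivision of $\partial P$ and have opposite signs. Therefore
\begin{equation}\label{diamond}
\sum_\cF\eps(\cF)\,G(F_1,\ldots,F_{i-1},F_{i+1},\ldots,F_n)=0
\end{equation}
for every group valued function $G$.

\begin{theorem}\label{symbol}
Let $n\ge2$. The map $\sigma:\cP_o^n\to\M_n$ is a valuation which satisfies \eqref{cross} and
\begin{equation}\label{sign}
\sigma(\phi P)=\sgn(\det\phi)\,\sigma(P)\qquad\text{for all }\phi\in\GL(n).
\end{equation}
\end{theorem}
\begin{proof}
\emph{Valuation property.} Fix affine subspaces $\R^n=L_0\supset L_1\supset\ldots\supset L_n$ with $\dim L_k=n-k$ and $0\notin L_1$. Choose a positively oriented orthonormal basis $u_1,\ldots,u_n$ with $u_k$ parallel to $L_{k-1}$ and normal to $L_k$. For an integer combination $f$ of indicator functions of polytopes in $L_{k-1}$ put
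\[(J_kf)(y)=\lim_{t\downarrow0}\big(f(y-tu_k)-f(y+tu_k)\big),\qquad y\in L_k.\]
Since $f$ is locally constant off finitely many hyperplanes, $J_k$ respects equality almost everywhere. For a polytope $F$ of full dimension in $L_{k-1}$, we have almost everywhere $J_k\one_F=\pm\one_{F'}$ if $F$ has a facet $F'\subset L_k$ with outer normal $\pm u_k$, and $J_k\one_F=0$ if it has no facet in $L_k$.

So the integer $J_n\cdots J_1\one_P$ is zero unless $P$ has a flag $\cF$ with $\aff F_k=L_k$ for all $k$. In that case it is the product of the signs of $\s{p_k-p_{k-1}}{u_k}$, where $p_0=0$. As $p_k-p_{k-1}$ lies in the span of $u_k,\ldots,u_n$, this product is $\eps(\cF)$. Thus
\[\sigma(P)=\sum_{L_1\supset\ldots\supset L_n}(J_n\cdots J_1\one_P)\,\{\tau(L_1),\ldots,\tau(L_n)\},\]
which depends additively on $\one_P$.

\emph{Cross-polytopes.} In the facet $[x_1e_1,\ldots,x_ne_n]$, where $x_i\in\{-a_i,b_i\}$, only the flag $F_k=[x_ke_k,\ldots,x_ne_n]$ has levels $1,\ldots,n$. It contributes $\sgn(x_1\cdots x_n)\{|x_1|,\ldots,|x_n|\}$. Summation gives \eqref{cross}.

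\emph{Invariance.} The group $\GL(n)$ is generated by unipotent upper triangular matrices, positive dilations, and transpositions of adjacent coordinates. Maps of the first kind change neither $\tau$ nor $\eps$. Dilation by $r$ adds to each symbol in \eqref{sigma} the $n$ symbols obtained from it by replacing one entry by $r$. By \eqref{diamond} the sum is unchanged.

Let $\pi$ exchange the coordinates $k$ and $k+1$, and put $\tau'(L)=\tau(\pi L)$. Since $\pi$ reverses the signs of flags, we have to show that
\begin{equation}\label{swap}
\sum_\cF\eps(\cF)\big(\{\tau(F_1),\ldots,\tau(F_n)\}-\{\tau'(F_1),\ldots,\tau'(F_n)\}\big)=0.
\end{equation}

First consider a point $p=(x,y)$ on a line $L$ in $\R^2$ with equation $\alpha x+\beta y=1$. For real $s,t$ write $(s\mid t)=\{|s|,|t|\}$ if $st\ne0$, and $(s\mid t)=0$ otherwise. Then
\[\{\tau(L),\tau(p)\}=-(\alpha\mid y),\qquad\{\tau'(L),\tau'(p)\}=(x\mid\beta).\]
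Indeed, $\tau(L)=1/|\alpha|$ and $\tau(p)=|y|$ if $\alpha y\ne0$, while $\tau(L)=\tau(p)$ if $\alpha y=0$. The second formula follows by symmetry. Moreover,
\[(\alpha\mid\beta)+(\alpha\mid y)+(x\mid\beta)+(x\mid y)=0.\]
If $\alpha\beta xy\ne0$, this is \eqref{steinberg} for $\alpha x+\beta y=1$. Otherwise $\alpha x=1$ or $\beta y=1$, and the terms cancel in pairs. Hence
\begin{equation}\label{planar}
\{\tau(L),\tau(p)\}-\{\tau'(L),\tau'(p)\}=(\alpha\mid\beta)+(x\mid y).
\end{equation}
The first term on the right depends only on $L$, and the second only on $p$. The computation remains valid when $n-2$ further entries are added to all symbols.

We now give each proper face $F$ of $P$ a rank and a label. If its level is not $k$ or $k+1$, then its rank is its level and its label is the number $\tau(F)=\tau'(F)$. Otherwise, its label is the projection $\bar F$ of $\aff F\cap\R^{k+1}$ to the $(x_k,x_{k+1})$-plane. This projection misses the origin, so it is a line or a point; accordingly the rank is $k$ or $k+1$. In this case $\tau(F)$ and $\tau'(F)$ are the planar quantities $\tau(\bar F)$ and $\tau'(\bar F)$.

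Along a flag the ranks do not decrease, and faces of equal rank have equal labels. Call a flag regular if its ranks are $1,\ldots,n$. Only regular flags contribute to \eqref{swap}. By \eqref{planar}, the left side of \eqref{swap} is the sum of two expressions of the form
\[\sum_{\cF\text{ regular}}\eps(\cF)\,g(\cF),\]
where $g$ is a function of the labels of the faces $F_i$ with $i\ne j$, for $j=k+1$ and $j=k$, respectively. On chains of $n-1$ proper faces, let $G$ be this function of the labels if the ranks are $1,\ldots,j-1,j+1,\ldots,n$, and let $G=0$ otherwise. The alternating sum
\[\sum_{i=1}^n(-1)^{i-j}\,G(F_1,\ldots,F_{i-1},F_{i+1},\ldots,F_n)\]
equals $g(\cF)$ for regular flags. For any other flag it is zero: if $F_l$ and $F_{l+1}$ have the same rank, then the terms $i=l$ and $i=l+1$ cancel and the others vanish. Multiply by $\eps(\cF)$ and sum over all flags. By \eqref{diamond} the result is zero, which proves \eqref{swap}.
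\end{proof}

This settles the `if' part of Theorem \ref{main2}.

\begin{lemma}\label{onto}
The elements $\Phi(Q)=(1,V_n(Q),V_n^*(Q),\sigma(Q))$ with $Q\in\cQ^n$ generate $\Z\oplus\R\oplus\R\oplus\M_n$.
\end{lemma}
\begin{proof}
With $Q_t=t^{1/n}Q$ we have
\begin{align*}
2\Phi(Q_4)-3\Phi(Q_2)+\Phi(Q)&=(0,3V_n(Q),0,0),\\
\Phi(Q_4)-3\Phi(Q_2)+2\Phi(Q)&=(0,0,\tfrac34V_n^*(Q),0).
\end{align*}
So the generated subgroup contains both copies of $\R$. By \eqref{cross} it then contains all elements $(1,0,0,\{x_1,\ldots,x_n\})$, among them $(1,0,0,0)$.
\end{proof}

Lemma \ref{onto} has three consequences. The data in Theorem \ref{main2} are unique. In every dimension in which that theorem holds, an invariant valuation which vanishes on $\cQ^n$ is zero. Finally, it suffices to prove the theorem for divisible $A$: every abelian group embeds in a divisible one, and if $\mu$ takes values in a subgroup, then so do its data.

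\subsection{The $1$-dimensional Case}

For real valued maps the following argument is contained in \cite{Lud02,HP16}.

\begin{lemma}\label{dim1}
Let $\nu:\cP_o^1\to A$ be a valuation.
\begin{enumerate}[(i)]
\item If $\nu(rI)=\nu(I)$ for all $I$ and $r>0$, then $\nu[-a,b]=\nu[-1,1]+\ell(b/a)$ with a homomorphism $\ell:\R_+\to A$.
\item If $A$ is a real vector space, $q\ne0$, and $\nu(rI)=r^q\nu(I)$ for all $I$ and $r>0$, then $\nu[-a,b]=a^qw_-+b^qw_+$ with $w_\pm\in A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The valuation property gives $\nu[-a,b]+\nu[-1,1]=\nu[-a,1]+\nu[-1,b]$. So $\nu[-a,b]=\nu[-1,1]+F(a)+G(b)$ with $F(1)=G(1)=0$. Put $q=0$ in case (i). Then
\[G(rb)-G(r)=\nu[-r,rb]-\nu[-r,r]=r^qG(b),\]
and likewise for $F$. In case (i), $F$ and $G$ are thus homomorphisms, and $F+G=0$. In case (ii), symmetry in $r$ and $b$ yields $(2^q-1)G(b)=(b^q-1)G(2)$, and likewise for $F$. This gives the asserted formula up to an additive constant, which vanishes by homogeneity.
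\end{proof}

\subsection{The $2$-dimensional Case}

In the next three lemmas, $A$ is divisible and $\mu:\cP_o^2\to A$ is an $\SL(2)$-invariant valuation. First we show that the shear term is accounted for by the polar area.

\begin{lemma}\label{shear2}
There is a $\psi\in\Hom(\R,A)$ such that the shear term of $\mu-\psi\circ V_2^*$ vanishes. The shear terms of constants, of $V_2$, and of $\sigma$ vanish.
\end{lemma}
\begin{proof}
By \eqref{equiv}, the valuation $I\mapsto\hat\mu(I,\cdot)\in\Hom(\R,A)$ is odd and homogeneous of degree $-2$. By Lemma \ref{dim1} there is a $\psi$ with
\[\hat\mu([-a,b],z)=\psi\big(\tfrac12(a^{-2}-b^{-2})z\big).\]
For small $z$, the polar of $[-ae_1,be_1,ze_1+e_2,-e_2]$ is given by $-1/a\le x_1\le1/b$ and $-1\le x_2\le1-zx_1$. By \eqref{small}, the shear term of $V_2^*$ is therefore $\frac12(a^{-2}-b^{-2})z$. This proves the first claim.

For constants and $V_2$ the second claim is clear from \eqref{small}. Since $\sigma$ is dilation invariant, \eqref{split} shows that $I\mapsto\hat\sigma(I,\cdot)$ is homogeneous of degree $0$. It is also homogeneous of degree $-2$, so it vanishes.
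\end{proof}

The values on $\cQ^2$ are governed by the cocycle equation, which is familiar from the theory of the Dehn invariant \cite{JKT}.

\begin{lemma}\label{quad}
There are a map $F:\R_+\to A$ and a map $\Theta:\R_+^2\to A$, which is a homomorphism in each argument and satisfies $\Theta(x,x)=0$, such that
\begin{equation}\label{Q2}
\mu[-ae_1,be_1,-ce_2,de_2]=\Theta\Big(\frac ba,\frac dc\Big)+F(ac)+F(bc)+F(ad)+F(bd)
\end{equation}
for all $a,b,c,d>0$.
\end{lemma}
\begin{proof}
For arguments in $\R^\times$ put $\Delta(x,y)=\sgn(xy)\one_{[0,xe_1,ye_2]}$ and
\[R(x,x';y,y')=\Delta(x,y)-\Delta(x',y)-\Delta(x,y')+\Delta(x',y').\]
This equals $\pm S([x',x];ye_2,y'e_2)$ and so belongs to $\Pi^2$. With $g(x,y)=\mu(R(x,1;y,1))$ we have $g(x,1)=g(1,y)=0$ and
\begin{equation}\label{rect}
\mu(R(x,x';y,y'))=g(x,y)-g(x',y)-g(x,y')+g(x',y').
\end{equation}
The matrix $\operatorname{diag}(y,1/y)$ maps $R(x,1;yz,y)$ to $R(xy,y;z,1)$. The counterclockwise quarter turn maps $R(x,1;y,1)$ to $-R(-y,-1;x,1)$. Hence
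\begin{gather}
g(xy,z)+g(x,y)=g(x,yz)+g(y,z),\label{cocycle}\\
g(x,y)+g(-y,x)-g(-1,x)=0.\label{rotation}
\end{gather}
Add \eqref{cocycle} for $(x,y,z)$ and $(z,x,y)$, and subtract it for $(x,z,y)$. This shows that $\gamma(x,y)=g(x,y)-g(y,x)$ is a homomorphism in each argument. We have $\gamma(-1,\cdot)=0$, because $\gamma(-1,-1)=0$ and positive numbers are squares. Put $\Theta(x,y)=\gamma(\sqrt{|x|},|y|)$. This is a homomorphism in each argument, $\Theta(x,x)=0$, and $\Theta(x,y)-\Theta(y,x)=2\Theta(x,y)=\gamma(x,y)$.

Consequently $g_0=g-\Theta$ is a symmetric solution of \eqref{cocycle}, and
\[(x,\alpha)(y,\beta)=(xy,\alpha+\beta+g_0(x,y))\]
makes $\R^\times\times A$ an abelian group. Its divisible subgroup $\{1\}\times A$ is a direct summand. So there is a homomorphism of the form $x\mapsto(x,F(x))$, and therefore
\[g(x,y)=\Theta(x,y)+F(xy)-F(x)-F(y)+F(1).\]
This formula persists if a constant or a homomorphism is added to $F:\R^\times\to A$. Put $E(x)=F(x)+F(-x)$. Equation \eqref{rotation} says that $\ell=E-E(1)$ is a homomorphism. Choose $e\in A$ with $2e=E(1)$ and replace $F(x)$ by $F(x)-\ell(\sqrt{|x|})-e$. Then $F$ is odd. Now \eqref{Q2} is \eqref{rect} for $R(b,-a;d,-c)$.
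\end{proof}

Triangles force the remaining relation of $\M_2$.

\begin{lemma}\label{triangle}
If $\hat\mu=0$, then $F$ is the sum of a constant and an additive map, and $\Theta(x,y)=0$ whenever $x+y=1$.
\end{lemma}
\begin{proof}
Let $p,q,r>0$. Up to $\SL(2)$ there is exactly one triple of vectors with $\det(v_1,v_2)=p$, $\det(v_2,v_0)=q$, and $\det(v_0,v_1)=r$, namely $v_0=e_1$, $v_1=re_2$, $v_2=-\frac pre_1-qe_2$. So for $T=[v_0,v_1,v_2]$ the value $\mu(T)$ is invariant under cyclic permutations of $(p,q,r)$. The triangle meets the first axis in $[-p/(q+r),1]$. By \eqref{split} and \eqref{Q2},
\[\mu(T)=\Theta\Big(\frac{q+r}p,\frac rq\Big)+F\Big(\frac{pq}{q+r}\Big)+F\Big(\frac{pr}{q+r}\Big)+F(q)+F(r).\]
Subtract the cyclically invariant expressions $F(p)+F(q)+F(r)$ and $\Theta(q/p,r/q)=\Theta(p,q)+\Theta(q,r)+\Theta(r,p)$. It follows that
\[\Theta\Big(1+\frac rq,\frac rq\Big)+F\Big(\frac{pq}{q+r}\Big)+F\Big(\frac{pr}{q+r}\Big)-F(p)\]
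is cyclically invariant. It does not change when $(p,q,r)$ is multiplied componentwise by $(1,t,t)$, and hence the same is true for $(t,1,t)$ and $(t,t,1)$. These elements generate the group $\R_+^3$, so the expression is a constant $k$. For $(p,q,r)=(x+y,x,y)$ we obtain
\begin{equation}\label{defect}
F(x)+F(y)-F(x+y)=k-\Theta\Big(1+\frac yx,\frac yx\Big).
\end{equation}

The right side depends only on $y/x$. So for each $t>0$ the map $x\mapsto F(tx)-F(x)$ is additive on $\R_+$ and extends to some $\chi_t\in\Hom(\R,A)$. From $\chi_2+2\chi_t=\chi_{2t}=\chi_t+t\chi_2$ we get $\chi_t=(t-1)\chi_2$. Evaluation at $1$ gives $F(t)=F(1)+\chi_2(t-1)$, which is the first claim.

Now \eqref{defect} shows that $\Theta(1+t,t)$ is constant, and its value is $\Theta(2,1)=0$. If $x+y=1$, then $t=y/x$ gives $0=\Theta(1/x,y/x)=-\Theta(x,y)$.
\end{proof}

\begin{theorem}\label{dim2}
Theorem \ref{main2} holds for $n=2$.
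\end{theorem}
\begin{proof}
We may assume that $A$ is divisible and, by Lemma \ref{shear2}, that $\hat\mu=0$. By Lemma \ref{triangle} we have $\Theta(x,y)=\theta\{x,y\}$ for a homomorphism $\theta:\M_2\to A$. By the same lemma, \eqref{Q2}, and \eqref{cross}, there are $c_0$ and $\psi_1$ such that $\mu-c_0-\psi_1\circ V_2-\theta\circ\sigma$ vanishes on $\cQ^2$. The shear term of this valuation vanishes by Lemma \ref{shear2}. By Lemma \ref{shear} the valuation is zero.
\end{proof}

\subsection{The $n$-dimensional Case}

For measurable real valued valuations, the next lemma is proved in \cite{HP14} by means of moment vectors. We use reflections instead.

\begin{lemma}\label{vanish}
Let $n\ge3$. An $\SL(n)$-invariant valuation $\mu:\cP_o^n\to A$ which vanishes on straight double pyramids is zero.
\end{lemma}
\begin{proof}
By Lemma \ref{shear} we have to show that $\hat\mu=0$. Put $m=n-1\ge2$.

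First let $Q=[P,-ae_m,be_m]$ with $P\in\cP_o^{m-1}$. We claim that $\hat\mu(Q,z)=0$ for all $z\in\R^m$. By additivity we may assume that $z$ is small and lies in $\R^{m-1}$ or in $\R e_m$. By \eqref{small},
\[\hat\mu(Q,z)=\mu[P,-ae_m,be_m,z+e_n,-e_n].\]
If $z\in\R^{m-1}$, this polytope is a rotated straight double pyramid with axis $e_m$, so the value is zero. If $z\in\R e_m$, it has the form $[P,R]$ with a polygon $R$ in the span of $e_m$ and $e_n$. The map $R\mapsto\mu[P,R]$ is an $\SL(2)$-invariant valuation which vanishes on $\cQ^2$. It is zero by Theorem \ref{dim2} and Lemma \ref{onto}. This proves the claim.

From now on $S$ is formed in $\R^m$. Let $f\in\Pi^{m-1}$. The claim and \eqref{chain} give $\hat\mu(S(f;se_m,te_m),\cdot)=0$ for all $s,t\ne0$. Applying \eqref{equiv} to a shear of $\R^m$, we get $\hat\mu(S(f;u,tu),\cdot)=0$ for all $u\in\R^m\setminus\R^{m-1}$ and $t\ne0$. Using \eqref{chain} once more, we find
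\begin{equation}\label{lines}
\hat\mu(S(f;su,tv),\cdot)=\hat\mu(S(f;u,v),\cdot)\qquad\text{for all }s,t\in\R^\times.
\end{equation}

Let $T=[v_0,\ldots,v_m]$ be a generic simplex in $\R^m$, let $\lambda_i$ be the barycentric coordinates of the origin, and put $w_i=\lambda_iv_i$. Thus $\sum w_i=0$. We show that
\begin{equation}\label{edges}
\hat\mu(T,t(w_j-w_k))=0\qquad\text{for all $j\ne k$ and $t\in\R$.}
\end{equation}
By \eqref{equiv} we may assume that $T$ is in the position described in Lemma \ref{simplices}. Then \eqref{lines} gives $\hat\mu(T,\cdot)=\pm\hat\mu(S(f;w_j,w_k),\cdot)$. Since $w_j+w_k\in\R^{m-1}$, there is a linear map $\rho$ of determinant $-1$ which fixes $\R^{m-1}$ pointwise and exchanges $w_j$ and $w_k$. It maps $\pyr(f,w_j)$ to $-\pyr(f,w_k)$, and therefore fixes $S(f;w_j,w_k)$. By \eqref{equiv} we have $\hat\mu(T,\rho z)=\hat\mu(T,z)$, and $z=tw_j$ yields \eqref{edges}.

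The vectors $w_j-w_k$ span $\R^m$, because their sum over $k$ is $(m+1)w_j$. Hence $\hat\mu(T,\cdot)=0$. Since generic simplices generate $\Pi^m$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{dim2} we may assume that $n\ge3$ and that the theorem holds in dimension $n-1$. Identify $I=[-a,b]$ with $[-ae_n,be_n]$. For each $I$ there are unique data with
\[\mu[P,I]=c_I+\alpha_I(V_{n-1}(P))+\beta_I(V_{n-1}^*(P))+\theta_I(\sigma(P)),\qquad P\in\cP_o^{n-1}.\]
By uniqueness, each of them is a valuation in $I$. For $r\in\R^\times$ and $\phi\in\GL(n-1)$ with $\det\phi=1/r$ we have $\mu[\phi P,rI]=\mu[P,I]$. Uniqueness and \eqref{sign} give
\[c_{rI}=c_I,\qquad\alpha_{rI}=|r|\,\alpha_I,\qquad\beta_{rI}=|r|^{-1}\beta_I,\qquad\theta_{rI}=\sgn(r)\,\theta_I.\]

We apply Lemma \ref{dim1} and then the case $r=-1$. We find $\alpha_I=(a+b)\alpha$ and $\beta_I=(a^{-1}+b^{-1})\beta$ with $\alpha,\beta\in\Hom(\R,A)$. Next, $c_I=c_0+\ell_0(b/a)$ with $\ell_0(x)=\ell_0(1/x)$. So $\ell_0$ vanishes on squares, and $c_I=c_0$. Finally, $2\theta_{[-1,1]}=0$, which implies $\theta_{[-1,1]}=0$ because $\M_{n-1}$ is divisible. So $\theta_I=\ell(b/a)$ with a homomorphism $\ell:\R_+\to\Hom(\M_{n-1},A)$. In view of \eqref{volumes}, we may subtract from $\mu$ a valuation $c_0+\psi_1\circ V_n+\psi_2\circ V_n^*$ and assume that
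\[\mu[P,I]=\ell(b/a)\big(\sigma(P)\big).\]

By \eqref{cross}, the value of $\mu$ on the element of $\cQ^n$ with ratios $x_i=b_i/a_i$ is
\[\Theta(x_1,\ldots,x_n)=\ell(x_n)\big(\{x_1,\ldots,x_{n-1}\}\big).\]
This is a homomorphism in each argument. A quarter turn in the last two coordinates gives $\Theta(\ldots,x,y)=\Theta(\ldots,1/y,x)=-\Theta(\ldots,y,x)$. So $\Theta$ is antisymmetric in all its arguments. Since $n-1\ge2$, it vanishes if $x_1=x_2$ or $x_1+x_2=1$. Hence it respects all relations of $\M_n$ and defines a homomorphism $\theta:\M_n\to A$.

The valuation $\nu=\mu-\theta\circ\sigma$ vanishes on $\cQ^n$. For fixed $I$, the valuation $P\mapsto\nu[P,I]$ vanishes on $\cQ^{n-1}$, so it is zero by the induction hypothesis and Lemma \ref{onto}. Lemma \ref{vanish} now gives $\nu=0$.
\end{proof}

\subsection{The Case of Convex Bodies}\label{bodies}

A \emph{corner} is a cone $C=H_{\xi_1}\cap\ldots\cap H_{\xi_n}$ with linearly independent $\xi_1,\ldots,\xi_n$. We say that a family of bodies in $\cK_o^n$ has the \emph{common corner} $C$ if there is an open neighborhood $U$ of the apex of $C$ with $K\cap U=C\cap U$ for all members $K$. These bodies are then contained in $C$. If $K$ and $K'$ are two of them and $C\setminus H_\xi\subset U$, then every valuation $\lambda$ satisfies
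\begin{equation}\label{local}
\lambda(K\cap H_\xi)-\lambda(K)=\lambda(K'\cap H_\xi)-\lambda(K').
\end{equation}
Indeed, by comparing both bodies with $K\cap K'$ we may assume that $K'\subset K$. Then \eqref{local} is the valuation property for $K=K'\cup(K\cap H_\xi)$.

Now let $\mu:\cK_o^n\to\R$ be an $\SL(n)$-invariant valuation which is upper semicontinuous at fixed volumes. Apply Theorem \ref{main2} to its restriction to $\cP_o^n$, and define on $\cK_o^n$
\[\nu=\mu-c_0-\psi_1\circ V_n-\psi_2\circ V_n^*.\]
Then $\nu$ has the properties assumed of $\mu$, and $\nu=\theta\circ\sigma$ on $\cP_o^n$. At a corner we can adjust both volumes without changing $\nu$.

\begin{lemma}\label{corner}
If $K_j\to K$ and the bodies $K,K_1,K_2,\ldots$ have a common corner, then $\limsup_j\nu(K_j)\le\nu(K)$.
\end{lemma}
\begin{proof}
Let $\xi_1,\ldots,\xi_n$ define the corner. For small $s>0$ put $\xi(s)=(\xi_1+\ldots+\xi_n)/(n(1-s))$ and $L^s=L\cap H_{\xi(s)}$. The parallelotope $B=\{x:|\s{\xi_i}{x}|\le1\text{ for all }i\}$ has the same corner. Both $B$ and $B^s$ are invariant under the linear reflection which exchanges the coordinates $\s{\xi_1}{x}$ and $\s{\xi_2}{x}$. So $\nu(B)=\nu(B^s)=0$ by \eqref{sign}. Passing from $B$ to $B^s$ removes a simplex of volume proportional to $s^n$, and it adds to $B^*$ the pyramid with base $[\xi_1,\ldots,\xi_n]$ and apex $\xi(s)$. By \eqref{local} there are $\alpha,\beta>0$ such that
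\[\nu(L^s)=\nu(L),\qquad V_n(L^s)=V_n(L)-\alpha s^n,\qquad V_n^*(L^s)=V_n^*(L)+\frac{\beta s}{1-s}\]
for all small $s$ and all $L\in\{K,K_1,K_2,\ldots\}$.

One such truncation creates $n\ge2$ new common corners. So we may assume from the outset that there are two common corners with different apexes. Truncating them with small parameters $s_1,s_2$ preserves $\nu$ and adds to $(V_n,V_n^*)$ the vector
\[\Psi(s_1,s_2)=\Big(-\alpha_1s_1^n-\alpha_2s_2^n,\ \frac{\beta_1s_1}{1-s_1}+\frac{\beta_2s_2}{1-s_2}\Big).\]
Fix small $s_1,s_2>0$, with $s_1/s_2$ so small that the Jacobian of $\Psi$ at $(s_1,s_2)$ is nonzero. Let $\tilde K$ be the corresponding truncation of $K$. By the inverse function theorem and the continuity of $V_n$ and $V_n^*$, for large $j$ there are truncations $\tilde K_j$ of $K_j$ whose parameters tend to $(s_1,s_2)$ and which have the same volume and polar volume as $\tilde K$. Then $\tilde K_j\to\tilde K$, and
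\[\limsup_j\nu(K_j)=\limsup_j\nu(\tilde K_j)\le\nu(\tilde K)=\nu(K).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The `if' part follows from Theorem \ref{LR}. By the same theorem, the converse follows once we know that $\nu$ vanishes on polytopes and is upper semicontinuous.

\emph{Creating corners.} Let $p$ be an exposed point of $K\in\cK_o^n$ and let $U$ be an open neighborhood of $p$. Then there is a corner $C$ with apex in $\inte K$ and $K\setminus\inte C\subset U$. To see this, choose $\xi$ with $\s{\xi}{x}<1=\s{\xi}{p}$ for all $x\in K\setminus\{p\}$. Take linearly independent $\xi_1,\ldots,\xi_n$ within distance $\delta$ of $\xi/(1-\delta)$ such that $\s{\xi_i}{(1-\delta)p}=1$. By compactness, they define such a corner if $\delta>0$ is small.

Let $K_j\to K$. Let $p_1,\ldots,p_N$ be exposed points of $K$ with pairwise disjoint neighborhoods $U_i$ and corresponding corners $C_i$, and put $D=C_1\cap\ldots\cap C_N$. After discarding finitely many $j$, all bodies $L\in\{K,K_1,K_2,\ldots\}$ satisfy $L\setminus\inte C_i\subset U_i$ and contain fixed neighborhoods of the apexes. So the bodies $L\cap C_i$ have the common corner $C_i$, and the bodies $L\cap D$ have the common corner $C_1$. For $2\le i\le N$, the union of $L\cap C_1\cap\ldots\cap C_{i-1}$ and $L\cap C_i$ is $L$. Adding the corresponding valuation identities gives
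\begin{equation}\label{caps}
(N-1)\,\nu(L)=\sum_{i=1}^N\nu(L\cap C_i)-\nu(L\cap D).
\end{equation}

\emph{The symbol term vanishes.} On polytopes, $\nu$ changes its sign under reflections. Applying Lemma \ref{corner} to a sequence and to its mirror image, we see that $\nu$ is continuous along convergent sequences in $\cP_o^n$ which have a common corner with their limit. By \eqref{caps} with $N=2$, it is continuous on $\cP_o^n$. Now \eqref{cross} and Lemma \ref{irregular} give $\theta=0$. Thus $\nu$ vanishes on $\cP_o^n$.

\emph{Upper semicontinuity.} If $L$ has a corner $C$, then $\nu(L)\ge0$. Indeed, take polytopes $P_j\supset L$ converging to $L$ and apply Lemma \ref{corner} to $P_j\cap C\to L$. In particular, $\nu(K_j\cap D)\ge0$ in the situation above. So \eqref{caps} and Lemma \ref{corner} yield
\begin{equation}\label{error}
\limsup_j\nu(K_j)\le\frac1{N-1}\sum_{i=1}^N\nu(K\cap C_i)=\nu(K)+\frac{\nu(K\cap D)}{N-1}.
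\end{equation}
If $K$ is a polytope, take $N=2$; the last term is then zero.

Otherwise $K$ has infinitely many exposed points, by Straszewicz's theorem. Fix $p_1$, $U_1$, and $C_1$ such that infinitely many of them lie outside the closure of $U_1$. Given $N$, choose $p_2,\ldots,p_N$ among the latter. As $U_2,\ldots,U_N$ shrink to these points, $K\cap D$ tends to $K\cap C_1$, and all these bodies have the common corner $C_1$. By Lemma \ref{corner} we can thus achieve $\nu(K\cap D)\le\nu(K\cap C_1)+1$. This bound is independent of $N$. Letting $N\to\infty$ in \eqref{error} completes the proof.
\end{proof}

\section{Corollaries}\label{cor}

Mild conditions eliminate all irregular terms from Theorem \ref{main2}. In the following result, the equivalence of (i) and (ii) is the theorem of Haberl and Parapatits \cite{HP16}. Condition (iii) covers, for instance, all nonnegative valuations.

\begin{theorem}\label{bounded}
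Let $n\ge2$. For an $\SL(n)$-invariant valuation $\mu:\cP_o^n\to\R$ the following are equivalent.
\begin{enumerate}[(i)]
\item There are $c_0,c_1,c_2\in\R$ with $\mu=c_0+c_1V_n+c_2V_n^*$.
\item $\mu$ is Borel measurable.
\item $\mu$ is bounded from one side on some nonempty open subset of $\cP_o^n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (i) implies (ii) and (iii). Write $\mu$ as in Theorem \ref{main2}. If (ii) holds, then the two identities in the proof of Lemma \ref{onto} show that $\psi_1$ and $\psi_2$ are measurable, hence linear. Then $\theta=0$ by \eqref{cross} and Lemma \ref{irregular}.

Assume (iii), and choose a simple polytope $P$ in the open set. Dilating $P$ shows that the additive function $(x,y)\mapsto\psi_1(x)+\psi_2(y)$ is bounded from one side on an arc of a hyperbola. The Minkowski sum of this arc with itself has interior points. So $\psi_1$ and $\psi_2$ are linear, and $\theta\circ\sigma$ is bounded from one side near $P$.

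By \eqref{sign} we may assume that $P$ and $B=[-1,1]^n$ have a common corner at $(1,\ldots,1)$. Let $\eta=(\eta_1,\ldots,\eta_n)$ range over the vectors close to $(1/n,\ldots,1/n)$ with $\sum\eta_i>1$. By \eqref{local}, whose proof stays within $\cP_o^n$ here, $\theta(\sigma(B\cap H_\eta))$ is bounded from one side. A flag of $B\cap H_\eta$ contributes to \eqref{sigma} only if each $F_k$ has level $k$ and $\tau(F_k)\ne1$. Then $F_k$ lies in no hyperplane $x_i=\pm1$ with $i\ge k$. Being contained in at least $k$ facets, it must be the face given by $\s{\eta}{x}=1$ and $x_1=\ldots=x_{k-1}=1$. Hence
\[\sigma(B\cap H_\eta)=\pm\Big\{\frac1{\eta_1},\frac{1-\eta_1}{\eta_2},\ldots,\frac{1-\eta_1-\ldots-\eta_{n-1}}{\eta_n}\Big\}\]
with a fixed sign. The Jacobian matrix of the entries with respect to $\eta$ is triangular and invertible, so they fill an open subset of $\R_+^n$. Lemma \ref{irregular} gives $\theta=0$.
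\end{proof}

Upper semicontinuous maps are locally bounded from above. For them the functions $\psi_1,\psi_2$ in Theorem \ref{main1} are therefore linear, and we recover Theorem \ref{HP}. We also obtain a centro-affine analog of Hadwiger's theorem on monotone valuations \cite{Had}, which involves no topological hypothesis.

\begin{theorem}
Let $n\ge2$. A map $\mu:\cK_o^n\to\R$ is an $\SL(n)$-invariant valuation which is increasing with respect to inclusion if and only if there are $c_0\in\R$ and $c_1,c_2\ge0$ with
\[\mu(K)=c_0+c_1V_n(K)-c_2V_n(K^*)\]
for every $K\in\cK_o^n$.
\end{theorem}
\begin{proof}
Only the necessity needs proof. An increasing map is locally bounded from above, so by Theorem \ref{bounded} the formula holds on $\cP_o^n$ with real constants. Approximation of $K$ by polytopes from inside and from outside extends it to $\cK_o^n$. Finally, $r\mapsto\mu(rK)$ is increasing. Letting $r\to\infty$ and $r\to0$ shows that $c_1\ge0$ and $c_2\ge0$.
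\end{proof}

\end{document}
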